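# Loss of all Hölder regularity for the incompressible porous media equation, and forced blow-up for every supercritical dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** On $\mathbb R^d$ and $\mathbb T^d$, $d\ge2$, we construct smooth compactly supported solutions of the unforced incompressible porous media (IPM) equation that leave every Hölder space $C^\eta$, $\eta>0$, in finite time. With a force that is smooth in space and time, the same singularity occurs in the presence of the dissipation $(-\Delta)^{\alpha/2}$, for every $\alpha<1$.

## 1. Introduction

Let $\Omega=\mathbb R^d$ or $\mathbb T^d$ with $d\ge2$, and let $\Lambda=(-\Delta)^{1/2}$. We study

$$\partial_t\rho+u\cdot\nabla\rho+\nu\Lambda^\alpha\rho=F,\qquad u=-\nabla P-\rho e_d,\qquad \operatorname{div}u=0. \tag{1.1}$$

### Previous results

For $\nu=0$, Córdoba and Martínez-Zoroa [4] proved blow-up of $\|\rho\|_{C^1}$ on $\mathbb R^2$, from $C_c^\infty$ data and with a compactly supported force in $L^\infty_tC^\infty_x$. Alpöge, Buckmaster and Coiculescu [1] obtained a space-time smooth force on $\mathbb T^2$. The strongest results I know are those of Zheng [10] and Dai [6], who proved gradient blow-up on $\mathbb T^2$ with $F=0$.

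All four theorems assert blow-up of first derivatives. In [1, 4, 10] the density at the singular time still belongs to $C^\eta$ for **every** $\eta<1$.

For $\nu>0$ the critical exponent is $\alpha=1$. Smooth unforced solutions are global for $1\le\alpha\le2$ [2, 9]; see [3] for the forced problem in the parallel case of critical SQG. I know of no earlier blow-up result for smooth finite-energy solutions of (1.1) with $\nu>0$, $\alpha>0$ and a smooth force.

### The new result

**Theorem 1.** Let $d\ge2$, $\Omega\in\{\mathbb R^d,\mathbb T^d\}$, $0<\alpha<1$ and $\nu\ge0$. There are $T>0$, a force $F$ and a solution $\rho\in C^\infty([0,T);H^\infty(\Omega))$ of (1.1) with the following properties.

As $t\uparrow T$, $\rho(t)$ converges uniformly to a continuous function that is not Hölder continuous of any positive order at the origin. In particular,

$$\lim_{t\uparrow T}\|\rho(t)\|_{C^\eta}=\infty\qquad\text{for every }\eta>0 .$$

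**(A)** If $\nu=0$, then $F\equiv0$. On $\mathbb R^d$, the functions $\rho(t)$ are supported in a fixed ball.

**(B)** If $\nu>0$, then $\rho(0)=0$ and $F\in C^\infty([0,T];H^\infty(\Omega))$. Moreover, $F$ vanishes to infinite order at $t=T$.

Part (A) removes the force from the theorem of [4] in its original setting of $C_c^\infty(\mathbb R^2)$ data, and does so in every dimension. On both domains it replaces blow-up of the gradient by blow-up of every Hölder norm. Part (B) covers the whole supercritical range. For $\nu>0$ I do not remove the force, and on $\mathbb R^d$ I do not claim that it has compact support.

### Method and credit

Several ideas come from earlier work.

- The cascade of oscillatory layers, each amplified by its predecessor and corrected to a slowly increasing order, is due to [4].
- Smoothing each stage to avoid a loss of derivatives follows [1].
- Asymmetric profiles, a one-sided bound on the pressure Hessian, and the resulting backward estimate for a displacement field come from [6, 10], which adapt ideas of [8].
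- The use of a mode that grows at more than half the maximal rate goes back to Grenier [7].

There are three new ingredients.

1. We construct waves with steep fronts, with estimates uniform in the steepness. One stage then multiplies the gradient by $\varepsilon^{-p}$ and the frequency by only $\varepsilon^{-p-4}$, with $p$ arbitrarily large.
2. An auxiliary wave turns the fronts to the horizontal within a bounded number of growth times. The nonoscillatory corrections can then be solved forward in time, which allows dissipation.
3. We make the force vanish to infinite order at the singular time. For $\nu=0$ it is then removed at the end by one backward Sobolev estimate.

### Notation

We write $u=U\rho$, where $U$ has symbol $m(\xi)=\xi_d\xi/|\xi|^2-e_d$, with $m(0)=-e_d$. The symbol is even, and

$$|m|\le1,\qquad m(\xi)\cdot\xi=0,\qquad m(e_d)=0,\qquad m(e_1)=-e_d.$$

Put $E(\rho)=\partial_t\rho+U\rho\cdot\nabla\rho+\nu\Lambda^\alpha\rho$. "Odd" refers to $x\mapsto-x$. If $\rho$ is odd, so is $U\rho$.

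With the convention $(\nabla u)_{ij}=\partial_ju_i$, the pressure Hessian is

$$H\rho:=\nabla^2P=-\nabla U\rho-e_d\otimes\nabla\rho. \tag{1.2}$$

Let $\lambda(\rho)(t)$ be the least $\lambda\ge0$ such that $H\rho(x,t)\le\lambda\,\mathrm{Id}$ for all $x$. It is subadditive in $\rho$.

We say that $b$ represents $\rho$ *in units* $(\ell,A)$ if $\rho(x,t)=A\ell\, b(x/\ell,At)$. Then $\nabla\rho=A\nabla b$, $\nabla U\rho=A\nabla Ub$ and $E(\rho)=A^2\ell E(b)$, where $\nu$ is replaced by $\nu\ell^{-\alpha}/A$ in $E(b)$. Taking $\ell=1$, we may assume $0\le\nu\le1$.

## 2. Waves with steep fronts

In this section the domain is $\mathbb R^d$ or a cubic torus of period at least $1$. Compactly supported functions are identified with their periodizations. No constant depends on the period.

### 2.1. Multipliers acting on oscillations

The following expansion is classical.

**Lemma 2.** Let $g$ be a real even symbol, smooth away from $0$ and homogeneous of degree $r\in[0,1)$. Let $q$ be smooth and supported in a fixed ball. Let $\varphi$ be real and smooth, with $|\nabla\varphi|\ge c>0$, on the $c$-neighbourhood of $\operatorname{supp}q$. For integers $J,k\ge0$ and real $|\kappa|\ge1$,

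$$\Big\|g(-i\nabla)(qe^{i\kappa\varphi})-|\kappa|^re^{i\kappa\varphi}\sum_{j=0}^J(i\kappa)^{-j}g_j[\varphi]q\Big\|_{H^k}\le C|\kappa|^{k-J}\|q\|_{C^M}.$$

Here $M=M(J,k,d)$, and $C$ depends on $\varphi$ only through $c$ and $\|\varphi\|_{C^M}$. The $g_j[\varphi]$ are differential operators whose coefficients are fixed real smooth functions of derivatives of $\varphi$, and $g_0[\varphi]=g(\nabla\varphi)$. If $\varphi$ is odd, $g_j[\varphi]$ changes parity by $(-1)^j$.

*Proof.* Extend $\varphi$ by a cutoff. By nonstationary phase, the Fourier transform of $qe^{i\kappa\varphi}$ decays faster than any power of $|\kappa|+|\xi|$ outside an annulus $|\xi|\sim|\kappa|$. On either domain we may therefore replace $g(\xi)$ by $g(\xi)\psi(\xi/\kappa)$, where $\psi$ is an even annular cutoff equal to $1$ near $\nabla\varphi(\operatorname{supp}q)$.

The new operator commutes with periodization. On $\mathbb R^d$ it gives, with a Schwartz kernel $\mathcal K$,

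$$|\kappa|^re^{i\kappa\varphi(x)}\int \mathcal K(y)e^{iy\cdot\nabla\varphi(x)}\,q\Big(x+\frac y\kappa\Big)\exp\Big(\frac i\kappa\int_0^1(1-z)\nabla^2\varphi\Big(x+\frac{zy}\kappa\Big)(y,y)\,dz\Big)dy .$$

Expand the last two factors in $1/\kappa$ to order $J$. The remainder and its first $k$ derivatives in $x$ are $O(|\kappa|^{-J-1}(1+|y|)^M)$, and they vanish unless $|x|\le C+|y|$. The integrated remainder thus decays rapidly in $x$, which gives the estimate on both domains.

Each term of the expansion is a real multiple of

$$(i\kappa)^{l-|\beta|}(\partial^\beta g)(\nabla\varphi)\,\partial^{\beta_0}q\,\partial^{\beta_1}\varphi\cdots\partial^{\beta_l}\varphi,$$

where $\beta=\beta_0+\dots+\beta_l$ and $|\beta_i|\ge2$ for $i\ge1$. This proves the remaining assertions. ∎

We write $m_j[\varphi]$ and $l_j[\varphi]$ for the operators belonging to $m(\xi)$ and $|\xi|^\alpha$.

### 2.2. Backgrounds

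Let $G\ge1$ and $0<\omega\le1$. We work on $-G\le t\le0$ and put

$$W(t)=e^{2t/3},\qquad \partial=(\nabla,\omega\partial_t).$$

A *background* is an odd $b\in C^\infty([-G,0];H^\infty)$ such that, with $v=Ub$ and for all $\beta$,

$$\|\partial^\beta\nabla b\|_\infty+\omega\|\partial^\beta v\|_\infty\lesssim1,\qquad \|\partial^\beta\nabla v\|_\infty\lesssim W+G^{-1},\qquad \|\nabla b\|_\infty\le\tfrac54+CW. \tag{2.1}$$

In this section, constants may depend on $d$, $\alpha$, the order of differentiation, the integer $J$ below, and the constants in (2.1) and (2.2). They do not depend on $G,\omega,\nu,\varepsilon,N$.

Let $D=\partial_t+v\cdot\nabla$. Let $\mathcal M$ be the class of functions with $\|\partial^\beta w(t)\|_2\lesssim W^2$ for all $\beta$.

**Lemma 3.** If $S\in\mathcal M$, the solution of

$$Dw+Uw\cdot\nabla b+\nu\Lambda^\alpha w=S,\qquad w(-G)=0,$$

belongs to $\mathcal M$.

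*Proof.* This linear problem has a unique $H^\infty$ solution by the energy method. Since $\operatorname{div}v=0$, $|m|\le1$ and $\Lambda^\alpha\ge0$,

$$\frac d{dt}\|\nabla^kw\|_2\le\Big(\frac54+C_k(W+G^{-1})\Big)\|\nabla^kw\|_2+C_k\|w\|_{H^{k-1}}+C_kW^2 .$$

The middle term is absent for $k=0$. Since $\int_{-G}^0(W+G^{-1})\,dt\le\frac52$ and $\frac54<\frac43$, induction on $k$ gives $\|w\|_{H^k}\lesssim W^2$. The bounds for powers of $\omega\partial_t$ follow inductively from the equation and (2.1). ∎

Let $X(y,t)$ be the flow of $v$, with $X(y,0)=y$. By (2.1), all spatial derivatives of positive order of $X$ and $X^{-1}$ are $\lesssim1$. Also $X(0,t)=0$. Hence the tube

$$\mathcal T=\{(X(y,t),t):|y|<2\}$$

lies over a ball of radius $\lesssim1$. Since $v(0,t)=0$, we have $|\partial^\beta v|\lesssim1$ on $\mathcal T$.

Fix an even $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi(0)=1$. Given a unit vector $\xi$, define $\varphi_0,\gamma,a$ on $\mathcal T$ by

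$$D\varphi_0=0,\quad \varphi_0(x,0)=\xi\cdot x;\qquad \gamma=-m(\nabla\varphi_0)\cdot\nabla b;\qquad Da=\gamma a,\quad a(x,0)=\chi(x).$$

Then $|\nabla\varphi_0|\gtrsim1$. We extend $a$ by zero.

Finally, let $N\ge1$ and $h(s)=N^{-1}+|\sin(s/2)|$. Let $f$ be smooth, odd and $2\pi$-periodic, with

$$|f^{(k)}|\lesssim h^{-k}\quad(k\ge0),\qquad f'\ge-2. \tag{2.2}$$

### 2.3. The wave

**Proposition 4.** Assume that $\gamma\ge\frac34$ on $\mathcal T\cap\{t<-1\}$. Let $J\ge d+3$, and let $\varepsilon$ be smaller than a suitable constant. Assume that

$$N\varepsilon^J\le1,\qquad \nu(N/\varepsilon)^\alpha\le\varepsilon,$$

and that the period, if any, is at least $1/\varepsilon$. Then there is an odd $\theta\in C^\infty([-G,0];H^\infty)$ with the following properties.

**(a)** $\|E(b+\theta)-E(b)\|_2\lesssim N\varepsilon^J$.

**(b)** For all $\beta$,
$$\|\partial^\beta\theta\|_2+\|\partial^\beta\theta\|_\infty+\|\partial^\beta U\theta\|_\infty\lesssim\varepsilon W(N/\varepsilon)^{|\beta|}.$$

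**(c)** For an odd phase $\varphi$,
$$\nabla\theta=af'(\varphi/\varepsilon)\nabla\varphi_0+O(\varepsilon N),\qquad \nabla U\theta=af'(\varphi/\varepsilon)\,m(\nabla\varphi_0)\otimes\nabla\varphi_0+O(\varepsilon N).$$

**(d)** If $\nu=0$ and $\partial_{x_d}\varphi_0\ge\frac12$ on $\mathcal T$, then $\lambda(\theta)\lesssim W$.

**(e)** If $\nu=0$, then $\theta$ is supported on forward trajectories of $v$ issuing from $\mathcal T\cup\operatorname{supp}b$.

If also $e^{-2G/3}\le\varepsilon^J$, then $\theta$ can be chosen to vanish near $t=-G$.

The point is that $N$ may be an arbitrarily large power of $1/\varepsilon$.

*Proof.* **Step 1: function classes.** Let $\mathcal A$ consist of the functions on $\mathcal T$ with $|\partial^\beta q|\lesssim1$ for all $\beta$. It contains $\varphi_0$ and $\gamma$.

Let $\mathcal P$ consist of the smooth functions $\Theta(x,t,s)$ that are $2\pi$-periodic in $s$, are supported in $x\in X(\overline B_1,t)$, and satisfy

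$$|\partial^\beta\partial_s^k\Theta|\lesssim Wh^{-k}\qquad\text{for all }\beta,k.$$

Write $\langle\cdot\rangle$ for the mean in $s$, and $\mathcal P_0$ for the elements of $\mathcal P$ of mean zero.

The class $\mathcal P$ is preserved by $\partial$, by $N^{-1}\partial_s$, by averaging, and by multiplication by $\mathcal A$. A product of two of its elements lies in $W\mathcal P\subset\mathcal P$, and $\langle W\mathcal P\rangle\subset\mathcal M$. The mean-zero primitive $\partial_s^{-1}$ preserves $\mathcal P_0$. We need two more facts:

$$V\in\partial_s^{-1}\mathcal P_0,\ \Theta\in\mathcal P\quad\Longrightarrow\quad (V-V|_{s=0})\,\partial_s\Theta\in W\mathcal P, \tag{2.3}$$

$$N^{-\alpha}|\partial_s|^\alpha\mathcal P\subset\mathcal P_0. \tag{2.4}$$

For (2.3), observe that $|\partial^\beta\partial_s^k(V-V|_{s=0})|\lesssim Wh^{1-k}$ for all $k\ge0$, and use the Leibniz rule.

For (2.4), write

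$$|\partial_s|^\alpha\Theta(s)=c_\alpha\int_{\mathbb R}\big(\Theta(s)-\Theta(s+r)\big)|r|^{-1-\alpha}dr .$$

To bound $k$ derivatives at $s_0$, split the kernel with a smooth cutoff equal to $1$ for $|r|\le h(s_0)/2$ and to $0$ for $|r|\ge h(s_0)$. In the near part, $h(s_0+r)\ge h(s_0)/2$, and we use the bound on $\partial_s^{k+1}\Theta$. In the convolution term of the far part, we put the derivatives on the kernel. Every term is $\lesssim Wh(s_0)^{-k-\alpha}$, and $h^{-\alpha}\le N^\alpha$.

**Step 2: profile equations.** We seek

$$\theta=\varepsilon\Theta(x,t,\varphi/\varepsilon)+\varepsilon^2w,\qquad \varphi\in\mathcal A,\quad\Theta\in\mathcal P_0,\quad w\in\mathcal M .$$

On profiles, $\nabla$ and $D$ act at fixed $s$. Put $\mu=\nu(N/\varepsilon)^\alpha/\varepsilon\in[0,1]$ and

$$\mathbf U=\sum_{j=0}^J\varepsilon^jm_j[\varphi]\partial_s^{-j}\Theta,\qquad \mathbf L=\sum_{j=0}^J\varepsilon^jl_j[\varphi]\partial_s^{-j}N^{-\alpha}|\partial_s|^\alpha\Theta,$$

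$$V=\sum_{j=1}^J\varepsilon^{j-1}\nabla\varphi\cdot m_j[\varphi]\partial_s^{-j}\Theta,\qquad V^\circ=V|_{s=0},\qquad Q=\mathbf U\cdot\nabla\Theta+(V-V^\circ)\partial_s\Theta .$$

Since $m(\xi)\cdot\xi=0$, we have $\mathbf U\cdot\nabla\varphi=\varepsilon V$. By Step 1, $\mathbf U,\mathbf L,V\in\mathcal P_0$ and $Q\in W\mathcal P$.

The Fourier coefficients of $\Theta$ in $s$ are $O(W)$ in every $C^M_x$. Apply Lemma 2 with $\kappa=n/\varepsilon$ and sum over $n\ne0$. The remainders

$$r=U\big[\varepsilon\Theta|_{s=\varphi/\varepsilon}\big]-\varepsilon\mathbf U|_{s=\varphi/\varepsilon},\qquad r'=\nu\Lambda^\alpha\big[\varepsilon\Theta|_{s=\varphi/\varepsilon}\big]-\varepsilon^2\mu\mathbf L|_{s=\varphi/\varepsilon}$$

then satisfy

$$\|r\|_{H^k}+\|r'\|_{H^k}\lesssim\varepsilon^{J+1-k}W\qquad(k\le J-2). \tag{2.5}$$

Direct substitution gives

$$E(b+\theta)-E(b)=\big[R_1\partial_s\Theta+\varepsilon R_2+\varepsilon^2R_3\big]_{s=\varphi/\varepsilon}+r\cdot\nabla(b+\theta)+r', \tag{2.6}$$

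where

$$\begin{aligned}
R_1&=D\varphi+\varepsilon^2(Uw\cdot\nabla\varphi+V^\circ),\\
R_2&=D\Theta+\mathbf U\cdot\nabla b+\varepsilon\big(Q-\langle Q\rangle+\mu\mathbf L\big)+\varepsilon^2(Uw\cdot\nabla\Theta+\mathbf U\cdot\nabla w),\\
R_3&=Dw+Uw\cdot\nabla b+\nu\Lambda^\alpha w+\langle Q\rangle+\varepsilon^2Uw\cdot\nabla w .
\end{aligned}$$

Including $V^\circ$ in $R_1$ makes the fronts $s\in2\pi\mathbb Z$ move with the fluid. This is what allows (2.3) to be used.

**Step 3: solution to order $J$.** Freeze $b,\nu,\mu,N$, and regard the explicit $\varepsilon$ in $\mathbf U,\mathbf L,V,R_i$ as a free parameter. Insert

$$(\varphi,\Theta,w)=\sum_{j=0}^J\varepsilon^j(\varphi_j,\Theta_j,w_j),\qquad \Theta_0=af(s).$$

Setting the coefficients of $\varepsilon^j$ in $R_1,R_2,R_3$ equal to zero gives

$$D\varphi_j=S_j^1,\qquad (D-\gamma)\Theta_j=S_j^2,\qquad Dw_j+Uw_j\cdot\nabla b+\nu\Lambda^\alpha w_j=S_j^3 .$$

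The source $S^1_j$ involves only coefficients of index less than $j$. The source $S_j^2$ involves also $\varphi_j$, and $S^3_j$ involves also $\varphi_j$ and $\Theta_j$. Moreover $S_0^1=S_0^2=0$. We solve the three equations in this order, with

$$\varphi_j|_{t=0}=\Theta_j|_{t=0}=0\quad(j\ge1),\qquad w_j|_{t=-G}=0\quad(j\ge0).$$

Inductively, Step 1 gives $S^1_j\in W\mathcal A$, $S_j^2\in\mathcal P_0$ and $S^3_j\in\mathcal M$. Integration along the flow gives $\varphi_j\in\mathcal A$, and Lemma 3 gives $w_j\in\mathcal M$.

For $\Theta_j$, the propagator from time $t'$ back to time $t\le t'$ is $\exp(-\int_t^{t'}\gamma\circ X)$. Its derivatives of order $k$ in $y$ are

$$\lesssim(1+t'-t)^ke^{-3(t'-t)/4}.$$

Since $\frac34>\frac23$ and $s$ is only a parameter, Duhamel's formula gives the spatial and $s$ bounds that define $\mathcal P_0$. Bounds on time derivatives follow from the equations.

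The same induction, with the parity statement of Lemma 2, shows that $\varphi_j$ and $w_j$ are odd and that $\Theta_j$ is odd under $(x,s)\mapsto(-x,-s)$. Hence $\theta$ is odd.

For small values of the parameter, $|\nabla\varphi|\gtrsim1$. The parameter derivatives of order $J+1$ of $R_1,R_2,R_3$ are then bounded in $\mathcal A,\mathcal P_0,\mathcal M$ respectively. The terms containing $D$ do not contribute, being polynomials of degree at most $J$. Taylor's theorem gives

$$R_1\in\varepsilon^{J+1}\mathcal A,\qquad R_2\in\varepsilon^{J+1}\mathcal P_0,\qquad R_3\in\varepsilon^{J+1}\mathcal M. \tag{2.7}$$

**Step 4: proof of (a), (b), (c), (e).** We have

$$\partial^\beta\big[\Theta|_{s=\varphi/\varepsilon}\big]=(N/\varepsilon)^{|\beta|}\,\Theta^\beta|_{s=\varphi/\varepsilon}\qquad\text{with }\Theta^\beta\in\mathcal P_0.$$

Applying (2.5) to $\Theta^\beta$ and using Sobolev embedding gives (b). In particular $|\nabla(b+\theta)|\lesssim N$, so (2.5)–(2.7) give (a).

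Let $\sigma=\partial_s\Theta$. Then $\partial_s\mathbf U=m(\nabla\varphi)\sigma+O(\varepsilon W)$. By (2.5) with $k=d+1$,

$$\nabla\theta=\sigma\nabla\varphi+O(\varepsilon W),\qquad \nabla U\theta=\sigma\,m(\nabla\varphi)\otimes\nabla\varphi+O(\varepsilon W), \tag{2.8}$$

where $\sigma$ is evaluated at $s=\varphi/\varepsilon$. Since $\sigma=af'+O(\varepsilon NW)$ and $\nabla\varphi=\nabla\varphi_0+O(\varepsilon)$, this proves (c).

If $\nu=0$, then $Dw_j$ is supported in the union of $\mathcal T$, $\operatorname{supp}b$ and the supports of the earlier $w_i$. This gives (e).

**Step 5: proof of (d).** Let $\nu=0$. By (2.7) and $N\varepsilon^J\le1$, we have $|\partial_sR_2|\lesssim W$. Differentiating the definition of $R_2$ in $s$ therefore gives

$$\Big(D+(\varepsilon\mathbf U+\varepsilon^2Uw)\cdot\nabla+\varepsilon(V-V^\circ)\partial_s\Big)\sigma=\tilde\gamma\sigma+O(W),$$

where

$$\tilde\gamma=-m(\nabla\varphi)\cdot(\nabla b+\varepsilon\nabla\Theta+\varepsilon^2\nabla w)-\varepsilon\partial_sV=\gamma+O(\varepsilon).$$

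Outside $\mathcal T$ we have $\sigma=0$, and the equation holds there with $\tilde\gamma=1$. Thus $\tilde\gamma$ is bounded, and $\tilde\gamma\ge0.7$ for $t<-1$. Along a characteristic in $(x,s)$,

$$\sigma(t)=e^{-\int_t^0\tilde\gamma}\sigma(0)+\int_t^0e^{-\int_t^{t'}\tilde\gamma}\,O(W(t'))\,dt'.$$

Since $\sigma|_{t=0}=\chi f'\ge-2$, we obtain $\sigma\ge-CW$. By (1.2) and (2.8),

$$H\theta=-\sigma\,\frac{\partial_{x_d}\varphi}{|\nabla\varphi|^2}\,\nabla\varphi\otimes\nabla\varphi+O(\varepsilon W)\le CW\,\mathrm{Id}.$$

**Step 6: switching on.** Suppose $e^{-2G/3}\le\varepsilon^J$. Let $\zeta(t)\in[0,1]$ be a translate of a fixed cutoff, vanishing near $-G$ and equal to $1$ for $t\ge1-G$. Then

$$E(b+\zeta\theta)-E(b)=\zeta\big(E(b+\theta)-E(b)\big)+\zeta'\theta+(\zeta^2-\zeta)U\theta\cdot\nabla\theta .$$

Where $\zeta\ne1$ we have $W\lesssim\varepsilon^J$. Hence $\zeta\theta$ also satisfies (a)–(e). ∎

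## 3. One stage of the cascade

From now on the singular time is $t=0$.

### 3.1. Parameters and states

Put $\vartheta=(1+\alpha)/2$. Fix an integer $p_0\ge\max(20,d+3)$ such that, for all $p\ge p_0$,

$$p\ge\vartheta(p+4),\qquad \alpha\Big(1+\frac{p+4}{p^2}\Big)+\frac1{p^2}\le\vartheta .$$

Call $(p,L,A)$ *admissible* if $p\ge p_0$ is an integer, $0<L<1/10$, and $L^{-\vartheta}\le A\le1/(2L)$. Here $L$ is a length and $A$ is the size of the gradient. Define

$$G=(\log L)^2,\qquad \varepsilon=L^{1/p^2},\qquad N=\varepsilon^{-p},\qquad \tau=L^{p^3},\qquad J=2p^5+p,$$

$$L'=\varepsilon^{p+4}L,\qquad A'=NA,\qquad G'=(\log L')^2 .$$

Then $(p,L',A')$ is admissible, and

$$L'\ge L^2,\qquad A'L'=\varepsilon^4AL,\qquad (L')^{-\alpha}\le\varepsilon A,\qquad N\varepsilon^J=\tau^2,\qquad \tau^{1/8}\le L^{50p}. \tag{3.1}$$

For each $p$, fix $K_p\in C_c^\infty(\{|x|<1,\ 0<t<1\})$ that is even in $x$, has integral $1$, and has vanishing moments of orders $1,\dots,J$. Put

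$$c_\beta(p)=\max_{p_0\le p'\le p}\|\nabla_{x,t}^\beta K_{p'}\|_{L^1},\qquad [g]_r(t)=\sup_\beta\frac{\|(L\nabla_{x,t})^\beta g(t)\|_{L^r}}{c_\beta(p)} .$$

This norm does not increase when $L$ decreases or $p$ increases.

A *state* with admissible parameters $(p,L,A)$ is an odd $\rho\in C^\infty((-\infty,0];H^\infty(\Omega))$ that vanishes for $t\le-1$ and satisfies the four conditions below. Its *window* is the interval $[-G/A,0]$.

- **(S1)** $[\rho]_2+[U\rho]_\infty\le1-AL$ for all $t\le0$.
- **(S2)** On the window,
$$[\nabla\rho]_\infty\le2A,\qquad [\nabla U\rho]_\infty\le AG^{-4},\qquad \|\nabla\rho\|_\infty\le\tfrac65A,$$
and $|\nabla\rho-Ae_d|\le AG^{-4}$ for $|x|\le GL$.
- **(S3)** On the window, $\|E(\rho)\|_2\le\tau$.
- **(S4)** If $\nu=0$, then $\int_{-1}^0\lambda(\rho)\,dt\le\log(1/L)$.

**Proposition 5.** For each $p\ge p_0$ there is $L_*(p)>0$ with the following property. Let $\rho$ be a state with parameters $(p,L,A)$ and $L\le L_*(p)$. Then there is $\rho'$, a state both for $(p,L',A')$ and for $(p+1,L',A')$, such that:

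**(i)** $\rho'=\rho$ for $t\le-G/A$, and $\|\rho'-\rho\|_\infty\le AL/8$ for all $t\le0$.

**(ii)** On $[-G/A,0]$,
$$\sum_{|\beta|\le p}\|\nabla^\beta_{x,t}E(\rho')\|_2\le\tau^{1/2},\qquad \|\rho'\|_{H^k}\le L^{-2k-1}\quad(k\le p).$$

**(iii)** If $\nu=0$, $\Omega=\mathbb R^d$ and $\rho$ is supported in $|x|\le R$ with $R\ge1$, then $\rho'$ is supported in $|x|\le R+A^{-1/2}$.

Moreover, states with $p=p_0$ and arbitrarily small $L$ exist. They can be taken compactly supported if $\nu=0$.

### 3.2. Proof of Proposition 5

Constants now depend only on $d,\alpha,p$ and the order of differentiation, and $L$ is taken small in terms of $d,\alpha,p$. In particular, $e^{-2G/3}\le\varepsilon^J$, and any fixed power of $G$ or $G'$ is much smaller than $1/\varepsilon$.

We use the following consequence of the Landau–Kolmogorov and Sobolev interpolation inequalities. Suppose that, on a time interval of length at least $\ell$, we have $\|g\|_2\lesssim\tau$ and $\|(\ell\nabla_{x,t})^\beta g\|_2\lesssim L^{-2}$ for all $\beta$. Then on that interval

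$$\|(\ell\nabla_{x,t})^\beta g\|_2\lesssim\tau^{7/8}L^{-2}\qquad\text{for all }\beta. \tag{3.2}$$

**Step 0: reducing the old force.** Let $b$ represent $\rho$ in units $(L,A)$, and let $\omega=AL$. Then $\partial$ corresponds to $L\nabla_{x,t}$. By (S1) and (S2), $b$ is a background on $[-G,0]$.

By (S1), $\|(L\nabla_{x,t})^\beta E(\rho)\|_2\lesssim L^{-1}$. Hence (S3), (3.2) and (3.1) give

$$\|\partial^\beta E(b)\|_2\lesssim\tau^{7/8}L^{-3-d/2}\le\tau^{3/4}.$$

Let $\zeta(t)\in[0,1]$ be smooth, equal to $0$ for $t\le-2$ and to $1$ for $t\ge-1$. Let $\theta_0$ solve the equation of Lemma 3 with $S=-\zeta E(b)$. Then $\theta_0\in\tau^{3/4}\mathcal M$. It is odd, vanishes for $t\le-2$, and satisfies

$$E(b+\theta_0)=(1-\zeta)E(b)+U\theta_0\cdot\nabla\theta_0=(1-\zeta)E(b)+O_{L^2}(\tau^{3/2}).$$

The function $b_1=b+\theta_0$ is again a background. For $|x|\le G$,

$$\nabla b_1=e_d+O(G^{-4}),\qquad \nabla Ub_1=O(G^{-4}).$$

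**Step 1: the steering wave.** Apply Proposition 4 to $b_1$, with $\xi=e_1$, with $f=2\sin s$, and with $1$ in place of $N$. The condition on the rescaled $\nu$ follows from $(L')^{-\alpha}\le\varepsilon A$.

The tube lies in $|x|\le G$. Since $D\nabla\varphi_0=-(\nabla v)^T\nabla\varphi_0$, we have on the tube

$$\nabla\varphi_0=e_1+O(G^{-3}),\qquad \gamma=1+O(G^{-3}).$$

So the growth hypothesis holds, and $a(0,t)=e^t(1+O(G^{-2}))$. We obtain $\theta_1$, vanishing near $t=-G$. By (c),

$$\nabla\theta_1(0,t)=2e^te_1+O(G^{-2}),\qquad \nabla U\theta_1(0,t)=-2e^te_d\otimes e_1+O(G^{-2}).$$

By (b), $|\partial^\beta\nabla\theta_1|+|\partial^\beta\nabla U\theta_1|\lesssim\varepsilon^{-|\beta|}W$.

Now pass to units $(\varepsilon^2L,A)$. That is, put

$$b_2(x,t)=\varepsilon^{-2}(b_1+\theta_1)(\varepsilon^2x,t)$$

and replace $\omega$ by $\varepsilon^2\omega$. Each derivative $\partial$ gains a factor $\varepsilon^2$, so $b_2$ is a background. For $|x|\le G$,

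$$\nabla b_2=e_d+2e^te_1+O(G^{-2}),\qquad \nabla Ub_2=-2e^te_d\otimes e_1+O(G^{-2}). \tag{3.3}$$

**Step 2: the steep wave.** Let $r_N=N/(N+2)$ and

$$f(s)=-2\operatorname{Im}\log(1-r_Ne^{is}),\qquad\text{so that}\qquad f'(s)=\frac{1-r_N^2}{|1-r_Ne^{is}|^2}-1 .$$

Then $|f|\le\pi$ and $-1\le f'\le N=f'(0)$. Also $|1-r_Ne^{is}|\gtrsim h(s)$, so (2.2) holds uniformly in $N$.

Take the background $b_2$ and $\xi=e_d$. By (3.3), along trajectories in the tube the vector $n=\nabla\varphi_0$ satisfies

$$\dot n=2e^tn_de_1+O(G^{-2}),\qquad n(0)=e_d.$$

With $z=1-e^t$ this gives

$$\nabla\varphi_0=e_d-2ze_1+O(G^{-1}),$$

$$\gamma=1-\frac{1-4ze^t}{1+4z^2}+O(G^{-1})=\frac{4z}{1+4z^2}+O(G^{-1}).$$

For $t<-1$ we have $\frac12<z<1$, so $\gamma\ge\frac45-O(G^{-1})\ge\frac34$. Also $\partial_{x_d}\varphi_0\ge\frac12$ on the whole tube. The condition on the rescaled $\nu$ holds because

$$\nu(\varepsilon^2L)^{-\alpha}A^{-1}(N/\varepsilon)^\alpha\le(L')^{-\alpha}/A\le\varepsilon .$$

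Proposition 4 gives $\theta_2$, vanishing near $t=-G$.

**Step 3: physical variables and smoothing.** Let $\theta$ be the sum of $\theta_0,\theta_1,\theta_2$, each converted to physical variables and extended by zero to $t<-G/A$. Since $N/(\varepsilon^3L)=\varepsilon/L'$, Step 0 and (b) give

$$\|\nabla_{x,t}^\beta\theta\|_2+\|\nabla_{x,t}^\beta\theta\|_\infty+\|\nabla_{x,t}^\beta U\theta\|_\infty\lesssim\varepsilon AL\,(\varepsilon/L')^{|\beta|}. \tag{3.4}$$

Converting from units $(\ell,A)$ with $\ell\le L$ multiplies the $L^2$ norm of a residual by $A^2\ell^{1+d/2}\le1$. Hence, on the window,

$$E(\rho+\theta)=(1-\zeta(At))E(\rho)+O_{L^2}(\tau^{3/2}).$$

Define

$$\theta^\flat(x,t)=\iint K_p(y,t')\,\theta(x-L'y,t-L't')\,dy\,dt',\qquad \rho'=\rho+\theta^\flat .$$

By the moment conditions, (3.4) and (3.1), the difference $\varsigma=\theta^\flat-\theta$ satisfies

$$\|\nabla_{x,t}^\beta\varsigma\|_2\lesssim\varepsilon^J(L')^{-|\beta|}\le\tau^{15/8}\qquad(|\beta|\le d+2). \tag{3.5}$$

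Also

$$E(\rho')-E(\rho+\theta)=\partial_t\varsigma+U\rho'\cdot\nabla\varsigma+U\varsigma\cdot\nabla(\rho+\theta)+\nu\Lambda^\alpha\varsigma .$$

On the window, $|U\rho'|\lesssim1$ and $|\nabla(\rho+\theta)|\lesssim L^{-2}$. Therefore

$$E(\rho')=(1-\zeta(At))E(\rho)+O_{L^2}(\tau^{3/2})\qquad\text{on }[-G/A,0]. \tag{3.6}$$

**Step 4: the new state.** Let $[\cdot]'_r$ be the norm with parameters $(p,L')$. Putting derivatives on the kernel gives

$$[g^\flat]'_r(t)\le\sup_{t-L'\le t'\le t}\|g(t')\|_{L^r}. \tag{3.7}$$

*(S1).* By (3.4) and (3.7),

$$[\rho']_2'+[U\rho']'_\infty\le1-AL+C\varepsilon AL\le1-A'L'.$$

*(S2).* Let $|t|\le2G'/A'$. Then $|At|\le2G'/N\le\varepsilon$. For the steep wave, at these times,

$$\nabla\varphi_0=e_d+O(\varepsilon),\qquad 0\le a\le1+O(\varepsilon),\qquad a|_{x=0}=1+O(\varepsilon).$$

Since $m(e_d)=0$, (c) gives

$$\|\nabla\theta_2\|_\infty\le(1+C\varepsilon)N,\qquad \|\nabla U\theta_2\|_\infty\lesssim\varepsilon N,\qquad \nabla\theta_2|_{x=0}=Ne_d+O(\varepsilon N).$$

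By (b), $|\nabla^2\theta_2|\lesssim N^2/\varepsilon$. In the units of Step 2, the physical ball $|x|\le G'L'$ has radius $G'\varepsilon^2/N$. The density and velocity gradients contributed by $\theta_0$ and $\theta_1$ are $\lesssim A\le\varepsilon A'$. Thus, in physical variables,

$$\|\nabla\theta\|_\infty\le(1+C\varepsilon)A',\qquad \|\nabla U\theta\|_\infty\lesssim\varepsilon A',\qquad |\nabla\theta-A'e_d|\lesssim\varepsilon G'A'\quad(|x|\le G'L').$$

The old state satisfies

$$[\nabla\rho]'_\infty+[\nabla U\rho]'_\infty+\|\nabla\rho\|_\infty\lesssim A\le\varepsilon A'.$$

Now use (3.7), with $L'\le G'/A'$, for the two bracket norms, and use (3.5) for the two pointwise bounds. Since $\varepsilon G'\ll(G')^{-4}$, condition (S2) follows on the new window.

*(S3).* On the new window $\zeta(At)=1$. For $p\ge20$,

$$\Big(1+\frac{p+4}{p^2}\Big)\Big(1+\frac1p\Big)^3<1.3 .$$

So (3.6) gives $\|E(\rho')\|_2\le C\tau^{3/2}\le(L')^{(p+1)^3}$.

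*(S4).* Let $\nu=0$. In their own units, $\lambda(\theta_0)$, $\lambda(\theta_1)$ and $\lambda(\theta_2)$ are all $\lesssim W$, by Step 0, (b) and (d) respectively. The integral $\int\lambda\,dt$ does not depend on the units. With (3.5), we obtain

$$\int_{-1}^0\lambda(\rho')\,dt\le\log(1/L)+C\le\log(1/L').$$

Hence $\rho'$ is a state for both triples.

Assertion (i) follows from (3.4) and the support of $K_p$.

For (ii), the new (S1) gives $\|\rho'\|_{H^k}\lesssim L^{-2k}$ and $\|(L'\nabla_{x,t})^\beta E(\rho')\|_2\lesssim L^{-2}$. By (3.6) and (3.2), for $|\beta|\le p$,

$$\|\nabla_{x,t}^\beta E(\rho')\|_2\lesssim\tau^{7/8}L^{-2-2p}\le\tau^{3/4}.$$

For (iii), use (e) and the same support property of $\theta_0$. The physical velocities are $\lesssim1$ and the physical tubes lie in $B_1$. So the radius of the support grows by at most $CG/A+L'\le A^{-1/2}$.

**Step 5: a first state.** Take $p=p_0$, $L$ small, $A=1/(2L)$ and $\rho=0$. Omit Steps 0 and 1. In Step 2, apply Proposition 4 to the background $0$ on the interval $[-1,0]$. There the growth hypothesis is vacuous, $\varphi_0=x_d$ and $a=\chi$.

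Multiply the resulting wave by a time cutoff with values in $[0,1]$ that vanishes near $-1$ and equals $1$ on $[-\frac12,0]$. Properties (b), (d), (e) persist, and (a), (c) hold on $[-\frac12,0]$.

The verification of (S1)–(S4) in Steps 3 and 4 uses (a) and (c) only for $|At|\le\varepsilon$. It therefore yields a state with parameters $(p_0,L',A')$, compactly supported if $\nu=0$. ∎

## 4. The cascade and the proof of (B)

Decrease $L_*(p)$, if necessary, so that $\varepsilon\le\frac12$ whenever $L\le L_*(p)$. Start from a state $\rho_1$ with $p_1=p_0$ and $L_1\le L_*(p_0)$, compactly supported if $\nu=0$. Apply Proposition 5 repeatedly, with $L_{n+1}=L_n'$, $A_{n+1}=A_n'$ and

$$p_{n+1}=\begin{cases}p_n+1&\text{if }L_{n+1}\le L_*(p_n+1),\\ p_n&\text{otherwise.}\end{cases}$$

Then $L_n\to0$, and therefore $p_n\to\infty$. The times $t_n=-G_n/A_n$ increase to $0$.

By (i), the states $\rho_n$ converge uniformly on $\Omega\times[-1,0]$ to a function $\rho$, and $\rho=\rho_{n+1}$ for $t\le t_{n+1}$. So $\rho\in C^\infty([-1,0);H^\infty)$, and $\rho(t)\to\rho_*:=\rho(\cdot,0)$ uniformly as $t\uparrow0$.

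Put $F=E(\rho)$. By (ii), on $[t_n,t_{n+1}]$,

$$\sum_{|\beta|\le p_n}\|\nabla_{x,t}^\beta F\|_2\le L_n^{p_n^3/2},\qquad \|\rho\|_{H^k}\le L_n^{-2k-1}\quad(k\le p_n). \tag{4.1}$$

Every space-time derivative of $F$ therefore tends to $0$ in $L^2$ as $t\uparrow0$. Hence $F\in C^\infty([-1,0];H^\infty)$, and $F$ vanishes to infinite order at $t=0$.

Oddness and (S2) give $\rho_n(L_ne_d,0)\ge\frac34A_nL_n$. By (i) and (3.1), $\|\rho-\rho_n\|_\infty\le\frac14A_nL_n$. Since $\rho_*(0)=0$,

$$\frac{\rho_*(L_ne_d)-\rho_*(0)}{L_n^\eta}\ge\frac12A_nL_n^{1-\eta}.$$

The ratio of consecutive right-hand sides is $\varepsilon_n^{4-\eta(p_n+4)}$. For each $\eta>0$ this is at least $2$ when $n$ is large. So $\rho_*$ is not Hölder continuous of any order at $0$. Hölder norms are lower semicontinuous under uniform convergence, so $\|\rho(t)\|_{C^\eta}\to\infty$.

After a translation in time, this proves Theorem 1 for $\nu>0$.

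For $\nu=0$ we have two further facts. By (S4),

$$\int_{t_n}^{t_{n+1}}\lambda(\rho)\,dt\le\log(1/L_{n+1})\le2\log(1/L_n). \tag{4.2}$$

On $\mathbb R^d$, the function $\rho$ is supported in a fixed ball, by (iii) and $\sum A_n^{-1/2}<\infty$.

## 5. Removing the force

In this section $\nu=0$. We use the standard local theory given by the energy method (see [2, 5]). Let $k>d/2+1$ be an integer. Data in $H^\infty$ generate a unique $H^\infty$ solution of $E(\varrho)=0$, both forward and backward in time. It continues as long as $\|\varrho\|_{H^k}$ stays bounded, and

$$\Big|\frac d{dt}\|\varrho\|_{H^l}\Big|\le C_l\|\varrho\|_{H^k}\|\varrho\|_{H^l}\qquad(l\ge k). \tag{5.1}$$

**Lemma 6 (backward stability).** For each integer $k>d/2+1$ there is $q=q(k,d)$ with the following property. Let $I=[t_-,t_+]$ have length at most $1$, let $R\ge2$, and let $0<\delta\le R^{-q}$. Suppose that $\rho\in C^\infty(I;H^\infty)$ and $F=E(\rho)$ satisfy

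$$\sup_I\|\rho\|_{H^{2k+2}}\le R,\qquad \int_I\lambda(\rho)\,dt\le\log R,\qquad \sup_I\|F\|_{H^{k+1}}\le\delta .$$

If $\varrho_+\in H^\infty$ and $\|\varrho_+-\rho(t_+)\|_{H^k}\le\delta$, then the solution of $E(\varrho)=0$ with $\varrho(t_+)=\varrho_+$ exists on $I$, and

$$\sup_I\|\varrho-\rho\|_{H^k}\le R^q\delta .$$

*Proof.* In this proof, $\lesssim$ allows a factor $R^C$, where $C=C(k,d)$ is independent of $q$. Put $u=U\rho$ and $H=H\rho$. By Sobolev embedding, $\rho$ and $u$ are $\lesssim1$ in $W^{k+2,\infty}$.

*The flow.* Let $X$ be the flow of $u$ with $X(y,t_+)=y$, and let $B=\nabla_yX$. By (1.2),

$$\partial_tB=-(H\circ X)B-e_d\otimes\nabla_y(\rho\circ X),\qquad \partial_t\nabla_y(\rho\circ X)=B^T(\nabla F\circ X).$$

Let $M=\sup_{y,t}|B|$. The second equation gives $|\nabla_y(\rho\circ X)|\le C(R+\delta M)$. Integrating the first backward and using $H\le\lambda(\rho)\mathrm{Id}$ gives

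$$M\le CR(R+\delta M).$$

Thus $M\lesssim1$ if $q$ is large. Since $\det B=1$, also $|B^{-1}|\lesssim1$.

Each higher derivative of $X$ solves a linear equation with propagator $B(t)B(t')^{-1}$, whose source involves only derivatives of $u$ and lower derivatives of $X$. Hence the derivatives of $X$ and $X^{-1}$ of orders $1,\dots,k+2$ are $\lesssim1$.

Define vector fields $Z_i$ by $(Z_ig)\circ X=\partial_{y_i}(g\circ X)$. They commute with each other and with $\partial_t+u\cdot\nabla$. For $j\le k$, the norm

$$|g|_j^2=\sum_{|\beta|\le j}\|Z^\beta g\|_2^2$$

is equivalent to the $H^j$ norm up to a factor $R^C$.

*The displacement.* On the interval of existence of $\varrho$, put

$$w=\varrho-\rho,\qquad v=Uw=-we_d-\nabla\pi,\qquad D=\partial_t+(u+v)\cdot\nabla .$$

Then $Dw=-F-v\cdot\nabla\rho$. Let $Y$ solve the linear problem

$$DY=Y\cdot\nabla u+v+S,\qquad S=\nabla\Delta^{-1}\operatorname{div}(Y\cdot\nabla v),\qquad Y(t_+)=0 .$$

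The right side is a bounded affine function of $Y$ in every Sobolev space, so $Y$ exists and is smooth. Since $\operatorname{div}S=\sum\partial_iY_j\,\partial_jv_i$, taking the divergence gives $D\operatorname{div}Y=0$. Hence $\operatorname{div}Y=0$.

Put $z=w+Y\cdot\nabla\rho$. Using (1.2) and

$$D\nabla\rho=\nabla F-(\nabla u)^T\nabla\rho+(\nabla^2\rho)v,$$

we find

$$DY=-HY-ze_d-\nabla\pi+S, \tag{5.2}$$

$$Dz=-F+Y\cdot\nabla F+S\cdot\nabla\rho+\nabla^2\rho(v,Y). \tag{5.3}$$

*Energy estimates.* Let $\mathcal E=|Y|_k+|z|_k$. From $w=z-Y\cdot\nabla\rho$,

$$\|w\|_{H^j}+\|v\|_{H^j}+\|\nabla\pi\|_{H^j}\lesssim|Y|_j+|z|_j\qquad(j\le k). \tag{5.4}$$

The field $S$ is a gradient and $H^{k-1}$ is an algebra. Therefore

$$\|S\|_{H^k}\lesssim\|Y\cdot\nabla v\|_2+\|\operatorname{div}S\|_{H^{k-1}}\lesssim\mathcal E^2 .$$

The usual transport commutator estimate, applied in the variable $y$, gives

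$$\|[Z^\beta,v\cdot\nabla]g\|_2\lesssim\|v\|_{H^k}\|g\|_{H^k}\qquad(|\beta|\le k).$$

So (5.3) yields

$$-\frac d{dt}|z|_k\lesssim\delta+\delta\mathcal E+\mathcal E^2. \tag{5.5}$$

Next apply $Z^\beta$ to (5.2), with $|\beta|\le j\le k$, and pair with $Z^\beta Y$. The pressure term vanishes for $\beta=0$. For $\beta\ne0$ it equals

$$\int Z^\beta\nabla\pi\cdot Z^\beta Y=\int[Z^\beta,\nabla]\pi\cdot Z^\beta Y-\int Z^\beta\pi\,[\operatorname{div},Z^\beta]Y .$$

The operators $Z^\beta$, $[Z^\beta,\nabla]$ and $[\operatorname{div},Z^\beta]$ have order at most $j$ and no term of order zero. The expression is thus $\lesssim\|\nabla\pi\|_{H^{j-1}}|Y|_j$ in absolute value. Also $\|[Z^\beta,H]Y\|_2\lesssim|Y|_{j-1}$. With (5.4) and the convention $|Y|_{-1}=0$, we get

$$-\frac d{dt}|Y|_j\le\lambda(\rho)|Y|_j+R^C\big(|Y|_{j-1}+|z|_k+\mathcal E^2\big). \tag{5.6}$$

Integrate (5.5) backward, and then (5.6) successively for $j=0,\dots,k$. Each use of Gronwall's inequality costs at most $e^{\int\lambda(\rho)}\le R$. Hence $\mathcal E^*(t)=\sup_{[t,t_+]}\mathcal E$ satisfies

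$$\mathcal E^*\le R^C\big(\delta+\delta\mathcal E^*+(\mathcal E^*)^2\big),\qquad \mathcal E^*(t_+)\le R^C\delta .$$

For $q$ large, a continuity argument gives $\mathcal E^*\le2R^C\delta$. By (5.4), $\|w\|_{H^k}\le R^q\delta$. This bound also continues $\varrho$ to all of $I$. ∎

### Proof of (A)

Let $\rho$ be the function of Section 4 with $\nu=0$. Let $\varrho_j$ be the unforced solution with $\varrho_j(t_j)=\rho(t_j)$, solved backward in time.

Fix an integer $k>d/2+1$. Choose $n(k)$ so that

$$p_n\ge\max\big(2k+2,\ (4k+5)\,q(k,d)\big)\qquad\text{for }n\ge n(k).$$

We claim that, for $n(k)\le n<j$, the solution $\varrho_j$ exists on $[t_n,t_{n+1}]$ and satisfies there

$$\|\varrho_j-\rho\|_{H^k}\le L_n^{p_n^2}. \tag{5.7}$$

We argue by downward induction on $n$. Apply Lemma 6 on $[t_n,t_{n+1}]$ with

$$R=L_n^{-(4k+5)},\qquad \delta=L_n^{p_n^2+p_n}.$$

The hypotheses on $\rho$ and $F$ follow from (4.1) and (4.2). The error at $t_{n+1}$ is zero if $n=j-1$. Otherwise it is at most

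$$L_{n+1}^{p_{n+1}^2}\le L_{n+1}^{p_n^2}=L_n^{p_n^2+p_n+4}\le\delta .$$

Finally, $R^q\delta\le L_n^{p_n^2}\le1$. This proves (5.7).

Let $t_*=t_{n(d+2)}$. By (5.7) with $k=d+2$, the $\varrho_j$ are bounded in $H^{d+2}$ on each compact subinterval of $[t_*,0)$, uniformly for large $j$. They are then bounded there in every $H^k$: use (5.7) for $t\ge t_{n(k)}$, and (5.1) for earlier times. The equation bounds their time derivatives.

By (S1) and (5.7), the velocities $U\varrho_j$ are uniformly bounded. On $\mathbb R^d$, all the $\varrho_j$ are therefore supported in one fixed ball.

By the Rellich and Arzelà–Ascoli theorems, a subsequence converges in every $H^k$, locally uniformly on $[t_*,0)$. The limit $\varrho\in C^\infty([t_*,0);H^\infty)$ satisfies $E(\varrho)=0$, and on $\mathbb R^d$ it is supported in that ball.

The limit inherits (5.7), so $\|\varrho(t)-\rho(t)\|_\infty\to0$ as $t\uparrow0$. Thus $\varrho(t)\to\rho_*$ uniformly, and $\rho_*$ is not Hölder continuous of any order at the origin. Translating $t_*$ to $0$ completes the proof of Theorem 1. ∎
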